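# ON THE MOTION OF A VISCOUS LIQUID BOUNDED BY ARBITRARY WALLS

Claude

*Autonomous unpublished manuscript*

## Introduction.

I. Leray's memoir of 1934¹ calls a motion *regular* when, among other conditions, its greatest speed $V(t)$ is locally bounded. For a liquid filling space it proves that a regular motion starts from every regular initial state. It also proves the structure theorem: every turbulent solution is regular on an open set of times of full measure. In part II of his introduction, Leray states his expectation that these conclusions extend to a liquid confined by arbitrary walls.

Part of this has been confirmed. Weak solutions exist in every domain, and so, for a short time, do solutions with finite Dirichlet integral $J(t)$.² Their speed is bounded when the walls are smooth, and the underlying linear estimate holds for Lipschitz walls.³ For arbitrary walls the missing step is a conjecture of Xie, pursued by Heywood.⁴ It asserts that a divergence-free field vanishing on the walls satisfies
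$$\sup|u|^2\le A\,\|\nabla u\|\,\|\tilde\Delta u\|, \tag{0}$$
where $\tilde\Delta$ is the Stokes operator, the norms are those of $L^2$, and $A$ is independent of the domain. The conjectured value is $1/3\pi$. Xie proved the analogue for the Laplacian. As far as I know, (0) has remained open even with an unspecified constant.

This paper disproves both Xie's conjecture and Leray's expectation.

*Theorem on slow flows. Let $q>6$. There are smooth domains $\Omega_n$ inside a fixed ball of $\mathbb R^3$, and forces $f_n$ with $|f_n|\le1$, for which the steady Stokes flows $u_n$ vanishing on $\partial\Omega_n$ satisfy $\|u_n\|_{L^q}\to\infty$.*

The norms on the right of (0) stay bounded, so (0) is false for every constant. The exponent is sharp, since Sobolev's inequality bounds $u_n$ in $L^6$.

*Irregularity theorem. There is a bounded connected open set of $\mathbb R^3$, with boundary smooth except at one point, in which every weak solution of the unforced Navier–Stokes equations that is bounded on an interval of time vanishes on that interval.*

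In this vessel the only regular motion is rest. Leray's local existence theorem and his structure theorem fail there for every nonzero initial state, however small and smooth.

II. The proof rests on the principle of the Pitot tube. A ball of radius $\delta$ in a slow stream of unit speed bears a pressure of order $1/\delta$. We place $N$ such balls at the tips of a hollow tree, thin enough to disturb the stream very little, and pierce each ball. The tree collects a flux of order $N\delta^2$ at a pressure of order $1/\delta$. Released through a single orifice, this flux attains a speed of order $N^{1/3}$.

The tools are classical. Obstacles of small capacity are treated as in homogenization theory,⁵ and the passage from one scale to the next is a compactness iteration of the kind used in elliptic regularity theory.

The scope of the result should be stated plainly. The irregularity is a linear effect of the walls and does not require $J(t)$ to become infinite. It does not decide Leray's principal question, whether an unforced motion filling space can become irregular. For that liquid, singularities have recently been obtained with a smooth force, and non-uniqueness without force.⁶

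*Summary of the paper.*

Chapter I collects the classical results that we use.

Chapter II determines the forces which a slow stream exerts on the tips of a thin tree.

Chapter III pierces the tree and proves the theorem on slow flows.

Chapter IV proves the irregularity theorem.

---

¹ J. Leray, Acta Math. 63 (1934), 193–248; see pp. 195, 217, 222, 244.

² E. Hopf, Math. Nachr. 4 (1951); H. Sohr, *The Navier–Stokes Equations*, Birkhäuser, 2001, ch. V.

³ J. G. Heywood, Indiana Univ. Math. J. 29 (1980); R. M. Brown and Z. Shen, ibid. 44 (1995).

⁴ W. Xie, Indiana Univ. Math. J. 40 (1991), and *On a three-norm inequality for the Stokes operator in nonsmooth domains*, Lecture Notes in Math. 1530 (1992); J. G. Heywood, *On a conjecture concerning the Stokes problem in nonsmooth domains*, in Mathematical Fluid Mechanics, Birkhäuser, 2001.

⁵ For the Stokes equations see G. Allaire, Arch. Rational Mech. Anal. 113 (1991).

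⁶ OpenAI, *Finite Time Blowup for Navier–Stokes* (2026); Z. Lei and X. Ren, arXiv:2611.41379; T. Y. Hou, X. Qin, P. Song and W. Zhang, arXiv:2611.06117, following the computer-assisted construction of Hou, Wang and Yang.

## I. Preliminaries.

**1.** *Notation.*

We take the viscosity equal to 1, which a change of the units of time and speed permits. We write $\|\cdot\|$ for the $L^2$ norm and $B(x,r)$ for an open ball. We put $Q(x,L)=x+(-L,L)^3$, $B_r=B(0,r)$ and $Q_L=Q(0,L)$.

A *test field* in an open set $G$ is a smooth divergence-free field with compact support in $G$. For bounded $G$, $\mathcal V(G)$ is the closure of the test fields in $H^1$. Fields are extended by zero.

The letter $A$ denotes numerical constants. In chapters II and III, $C$ denotes constants which may depend on the parameters $K,a,\theta$ of the tree, but on neither its height nor the size of its holes.

**2.** *Results used without proof.*⁷

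a) Let $G$ be bounded, open and connected, and satisfy the interior cone condition. If $g\in L^2(G)$ has mean zero, there is $\zeta\in H^1_0(G)$ with
$$\operatorname{div}\zeta=g,\qquad \|\nabla\zeta\|\le c(G)\|g\|.$$
If $g\in C_c^\infty(G)$, then $\zeta\in C_c^\infty(G)$, with the corresponding bounds for higher derivatives. The constant is invariant under dilation. For a union of boxes it depends only on their number, the diameter of $G$, and lower bounds for their sides and for the overlaps which connect them.

It follows that every divergence-free field in $H_0^1(G)$ belongs to $\mathcal V(G)$.

b) A *slow flow* is a solution of $\Delta u=\nabla p$, $\operatorname{div}u=0$. The fields $\nabla u$, $\nabla p$ and their derivatives are locally bounded by constants times $\|\nabla u\|$. This holds in the interior, and up to smooth portions of the boundary on which $u=0$. In a smooth bounded domain, the Stokes problem with force $f\in L^2$ has a solution with $\|u\|_{H^2}\le c\|f\|$.

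c) A bounded weak solution of the unforced Navier–Stokes or time-dependent Stokes equations in a smooth bounded domain is analytic in $x$ at every interior instant.

**3.** *Flow past an obstacle.*

Let $F$ be compact. Consider the smooth divergence-free fields which vanish near $F$ and are constant near infinity. Let $\mathcal E(F)$ be their completion for the norm $|u(\infty)|+\|\nabla u\|$, and let $\mathcal E_0(F)$ be the subspace where $u(\infty)=0$.

We denote by $u[F,U]$ the element of $\mathcal E(F)$ with $u(\infty)=U$ which minimizes $\|\nabla u\|$. It is linear in $U$ and is characterized by
$$\int\nabla u:\nabla\varphi=0\qquad(\varphi\in\mathcal E_0(F)).$$
Suppose $F$ is smooth and has connected complement. Then, by a), $\mathcal E(F)$ contains every divergence-free $u$ which vanishes on $F$ and satisfies $\nabla u\in L^2$, $u-U\in L^6$.

A *flow past $F$ in $Q_2$* is a divergence-free field $u\in H^1(Q_2)$ which vanishes on $F$ and satisfies $\int\nabla u:\nabla\varphi=0$ for all $\varphi\in\mathcal V(Q_2\setminus F)$. For such a field we put
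$$m(u)=\text{the mean of }u\text{ over }Q_2,\qquad e(u)=\|\nabla u\|_{L^2(Q_2)}.$$

---

⁷ For a), due to Bogovskii, and b), see G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed., §§ III.3–5 and IV.4–6. For c), see K. Masuda, Proc. Japan Acad. 43 (1967), and C. Kahane, Arch. Rational Mech. Anal. 35 (1969).

## II. Slow flow past a thin tree.

**4.** *The tree.*

Let $K$ be a multiple of 16, let $b=K/16$, and let $0<10\theta<a<1/K$. Define a stalk, a crossbar and $b$ points:
$$S=[-\theta,\theta]^2\times[-4,\theta],\qquad R=[-\tfrac12,\tfrac12]\times[-\theta,\theta]^2,$$
$$y_i=\Big(\frac{8i}K-\frac14,\ 0,\ \frac4K\Big)\qquad(1\le i\le b).$$
The trees are
$$T_0=S\cup\overline{B_a},\qquad T_{n+1}=S\cup R\cup\bigcup_{i=1}^b\,(y_i+K^{-1}T_n).$$

The *root* is the node of generation 0, with centre 0. A node $\nu$ of generation $j<n$ with centre $x_\nu$ has $b$ children, with centres $x_\nu+K^{-j}y_i$. The $b^n$ nodes of generation $n$ are the *tips*. The *coordinates of $\nu$* are those given by $x\mapsto x_\nu+K^{-j}x$.

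The following facts are immediate by induction.

- $T_n$ is the closure of a Lipschitz domain, its complement is connected, and $T_n\setminus S\subset\overline{Q_{1/2}}$.
- The cubes $Q(x_\nu,2K^{-j})$ of one generation are disjoint.
- In the coordinates of $\nu$, the part of $T_n$ lying in $Q_2$ is $T_{n-j}\cap Q_2$.
- For $n\ge1$, the box $D=(-2,2)^2\times(5/K,2)$ does not meet $T_n$. It contains $x^*=(0,0,\frac32)$ and the points $y_i+x^*/K$.

**5.** *A thin tree is almost invisible.*

*Lemma 1.* Fix $K$. Let $T^k$ be trees of arbitrary heights for which $a\to0$. Let $G$ be $Q_2$ or $Q_6$. Every test field $\varphi$ in $G$ is the limit in $H^1$ of test fields $\varphi_k$ in $G\setminus T^k$.

Fix $l\ge1$. Let $E$ be the union of the closed cubes $\overline{Q(x_\nu,K^{-l})}$ of generation $l$. Let $Z$ be the union of the axes of the stalks and crossbars of generations at most $l$. Any neighbourhood of $E\cup Z$ contains $T^k$ for large $k$.

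Near each centre $x_\nu$ write $\varphi=\operatorname{curl}\psi_\nu$, where
$$\psi_\nu(x)=-(x-x_\nu)\times\int_0^1 s\,\varphi\big(x_\nu+s(x-x_\nu)\big)\,ds .$$
Let $\chi_\nu$ be a cut-off at scale $K^{-l}$, equal to 1 near $\overline{Q(x_\nu,K^{-l})}$ and supported in the doubled cube. The field
$$\varphi'=\varphi-\sum_\nu\operatorname{curl}(\chi_\nu\psi_\nu)$$
is a test field in $G\setminus E$. Since $\psi_\nu(x_\nu)=0$,
$$\|\nabla(\varphi-\varphi')\|^2\le c(\varphi)\,b^lK^{-l}=c(\varphi)\,16^{-l}.$$

The set $Z$ is a finite union of segments and has capacity zero. Hence $\varphi'\in H_0^1(G\setminus(E\cup Z))$. This open set is a connected finite union of boxes, so by § 2 a), $\varphi'$ is a limit of test fields in it. Letting $l\to\infty$ proves the lemma.

The same cut-off shows that test fields vanishing near a given finite set are dense in $\mathcal V(G)$ for any bounded open $G$.

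**6.** *Passage from a node to its children.*

By § 2 b), there is a numerical constant $A_0\ge1$ such that every slow flow in the whole of $Q_2$ satisfies
$$|u-m(u)|+|\nabla u|\le A_0\,e(u)\quad\text{in }Q_1. \tag{2.1}$$
From now on $K\ge32A_0$.

*Lemma 2.* Let $0<\eta\le1/4A_0$, and let $a$ be small enough in terms of $K$ and $\eta$. Let $n\ge1$, and let $u$ be a flow past $T_n$ in $Q_2$ with $e(u)\le\eta|m(u)|$. Then the fields $u_i(x)=u(y_i+x/K)$ satisfy
$$e(u_i)\le\eta|m(u_i)|,\qquad \tfrac12|m(u)|\le|m(u_i)|\le2|m(u)|.$$

Otherwise there are counterexamples $u^k$, $T^k$ with $a\to0$ and $|m(u^k)|=1$. A subsequence converges to a field $u$, weakly in $H^1(Q_2)$ and strongly in $L^2$. By Lemma 1, $u$ is a slow flow in all of $Q_2$. Also $|m(u)|=1$ and $e(u)\le\eta$.

We show that the convergence is strong in $H^1(Q_1)$. Choose a test field $\varphi$ in $Q_2$ equal to $u$ on $Q_{7/4}$, and take $\varphi_k$ from Lemma 1. The fields $z_k=u^k-\varphi_k$ vanish on $T^k$. On $Q_{7/4}$ they tend to zero weakly in $H^1$ and strongly in $L^2$.

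Let $\chi\in C_c^\infty(Q_{7/4})$ be nonnegative and equal to 1 near $\overline{Q_1}$. The set $Q_2\setminus(\overline{Q_1}\cup S)$ is a union of nine boxes whose sides and connecting overlaps are bounded below independently of $\theta$. In this set, § 2 a) therefore gives fields $\zeta_k$ with
$$\operatorname{div}\zeta_k=z_k\cdot\nabla\chi,\qquad\|\nabla\zeta_k\|\to0 .$$
Testing the equation of $u^k$ with $\chi z_k-\zeta_k$ gives
$$\int\chi|\nabla z_k|^2=-\int\nabla\varphi_k:\nabla(\chi z_k)-\int\nabla z_k:(z_k\otimes\nabla\chi)+\int\nabla u^k:\nabla\zeta_k\ \longrightarrow\ 0 .$$

Hence $m(u_i^k)\to m(u_i)$ and $e(u_i^k)\to e(u_i)$. But (2.1) yields
$$|m(u_i)-m(u)|\le\tfrac14,\qquad e(u_i)\le8A_0\eta/K\le\eta/4 .$$
So $u^k$ satisfies the conclusion for large $k$, a contradiction.

**7.** *The force on a tip.*

On the surface of an obstacle let $\mathbf n$ be the normal pointing into the liquid, and put
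$$\tau=\partial_{\mathbf n}u-p\,\mathbf n .$$
Stokes's flow past $B_a$, with velocity $m$ at infinity, is
$$u_S=\Big(1-\frac{3a}{4|x|}-\frac{a^3}{4|x|^3}\Big)m-\Big(\frac{3a}{4|x|^3}-\frac{3a^3}{4|x|^5}\Big)(m\cdot x)\,x,\qquad p_S=-\frac{3a\,m\cdot x}{2|x|^3}.$$
For this flow $\tau=\frac3{2a}m$ at every point of the sphere.

*Lemma 3.* Let $\theta$ be small enough in terms of $a$ and $\eta$. Let $u$ be a flow past $T_0$ in $Q_2$ with $m=m(u)$, $e(u)\le\eta|m|$ and $p(x^*)=0$. Then on the cap $\partial B_a\cap\{x_3>-a/2\}$,
$$\Big|\tau-\frac3{2a}m\Big|\le A_1(\eta+\sqrt a)\,\frac{|m|}a ,$$
where $A_1$ is numerical.

Take $|m|=1$ and put $\varepsilon=\eta+\sqrt a$. As $\theta\to0$ with $a$ fixed, such flows converge weakly, along subsequences, to flows past $\overline{B_a}$ alone. Indeed the axis of the stalk can be removed as in Lemma 1. By § 2 b), $\tau$ converges uniformly on the cap. It therefore suffices to prove the estimate for a flow past the ball.

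The field $z=u-u_S$ is then a flow past the ball, with $\|z\|_{H^1(Q_2)}\le A\varepsilon$. Let $z_1$ be the slow flow in all of $Q_2$ with the same boundary values. In $Q_1$, $z_1$ and its first two derivatives are at most $A\varepsilon$.

The difference $z-z_1$ minimizes the Dirichlet integral among divergence-free fields of $H_0^1(Q_2)$ equal to $-z_1$ on $B_a$. Comparison with a cut-off of the vector potential of $-z_1$, as in § 5, gives $\|\nabla(z-z_1)\|\le A\varepsilon\sqrt a$. Consequently
$$\|\nabla z\|_{L^2(B_t)}\le A\varepsilon(\sqrt a+t^{3/2})\qquad(a\le t\le1).$$

Apply § 2 b) on the shells $t\le|x|\le2t$, with $t=a,2a,4a,\dots$. On each shell, $|\nabla z|$ and the oscillation of the pressure of $z$ are at most $A\varepsilon(\sqrt a\,t^{-3/2}+1)$. Summing, we find that the pressure of $z$ on the sphere differs from its value at $x^*$ by at most $A\varepsilon/a$. Since $|p_S(x^*)|\le Aa$, the lemma follows.

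**8.** *The forces on all the tips.*

Let $\gamma\in(0,1)$ and a unit vector $U$ be given. Put $u=u[T_n,U]$, and normalize its pressure by $p(x^*)=0$. Fix $\eta\le1/4A_0$ with $A_1\eta\le\gamma/2$.

Let $\varphi$ be a test field in $Q_6$ equal to $U$ on $Q_5$. By Lemma 1, the competitors $U-\varphi+\varphi_k$ show that $\|\nabla u\|\to0$ as $a\to0$, uniformly in $n$. For small $a$, Sobolev's inequality then gives
$$\|\nabla u\|\le\tfrac12,\qquad \tfrac12\le|m(u)|\le2,\qquad e(u)\le\eta|m(u)| .$$

Lemma 2 now applies successively at all nodes. Let $m_\nu$ be the mean of $u$ on $Q(x_\nu,2K^{-j})$. The length $|m_\nu|$ changes by a factor of at most 2 from a node to a child. At every tip, therefore,
$$2^{-n-1}\le|m_\nu|\le2^{n+1}. \tag{2.2}$$

Put $p_\nu=p(x_\nu+K^{-j}x^*)$. Apply § 2 b) in the box $D$, in the coordinates of $\nu$. For a child $\mu$ of $\nu$ we obtain
$$|p_\mu-p_\nu|\le c_KK^j|m_\nu|,$$
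with $c_K$ depending on $K$ only. Since $K>2$, summation along a branch gives $|p_\nu|\le c_K'K^n|m_\nu|$ at every tip.

Now fix $a$, small enough for the above and such that $A_1\sqrt a+c_K'a\le\gamma/2$. Then fix $\theta$ as in Lemma 3. We conclude:

*For every $n$, on the cap of the ball of every tip $\nu$,*
$$\Big|\tau-\frac{3K^n}{2a}m_\nu\Big|\le\gamma\,\frac{K^n|m_\nu|}a. \tag{2.3}$$

Let $\xi=(0,0,-4)$ be the centre of the bottom face of the first stalk. Outside $Q_1$ the geometry does not depend on $n$. So § 2 b) also gives
$$|\tau|\le C\quad\text{on }\partial T_n\cap B(\xi,\theta/2). \tag{2.4}$$

## III. Concentration of the flow in an orifice.

**9.** *Piercing the tree.*

On the ball of each tip $\nu$, choose a point $\xi_\nu$ of the closed upper hemisphere at which $\mathbf n$ is parallel to $m_\nu$. Then
$$\frac{3K^n}{2a}m_\nu=P_\nu\,\mathbf n(\xi_\nu)$$
for a real number $P_\nu$. By (2.2) and the pigeonhole principle, there are a number $P$ and a set $\mathcal N$ of $N$ tips such that
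$$N\ge c_\gamma\,b^n/n,\qquad |P|\ge(K/2)^n,\qquad|P_\nu-P|\le\gamma|P|\quad(\nu\in\mathcal N). \tag{3.1}$$

Let $0<\vartheta\le\gamma a/100$, and put
$$r=\vartheta K^{-n},\qquad\rho=N^{1/3}r .$$
Since $N\le b^n$, we have $\rho\to0$ as $n\to\infty$. We take $n$ so large that $\rho<\theta/100$. Define the holes, the orifice and the pierced wall by
$$H_\nu=\partial T_n\cap B(\xi_\nu,r),\qquad H=\partial T_n\cap B(\xi,\rho),$$
$$\Sigma=\partial T_n\setminus\Big(H\cup\bigcup_{\nu\in\mathcal N}H_\nu\Big).$$
The set $\Sigma$ is compact. Its complement is connected and includes the inside of the tree. By (2.3) and (3.1),
$$|\tau-P\mathbf n|\le5\gamma|P|\quad\text{on }H_\nu\qquad(\nu\in\mathcal N). \tag{3.2}$$

Let $v=u[\Sigma,U]$. Since $u\in\mathcal E(\Sigma)$, the field $w=v-u$ belongs to $\mathcal E_0(\Sigma)$, and $\|\nabla v\|\le\frac12$. For a test field $\varphi$ in $\mathbb R^3\setminus\Sigma$, integration by parts outside the tree gives
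$$\int\nabla w:\nabla\varphi=-\int\nabla u:\nabla\varphi=\int_{H}\tau\cdot\varphi+\sum_{\nu\in\mathcal N}\int_{H_\nu}\tau\cdot\varphi .$$

Let $\Phi(\varphi)=\int_H\varphi\cdot\mathbf n$ be the flux leaving through the orifice. By incompressibility, the total flux leaving through the holes is $-\Phi(\varphi)$.

The field $\varphi$ vanishes on the wall around each hole. The trace and Poincaré inequalities therefore give
$$\int_{H_\nu}|\varphi|\le Ar^{3/2}\|\nabla\varphi\|_{L^2(B(\xi_\nu,2r))},\qquad\int_H|\varphi|\le A\rho^{3/2}\|\nabla\varphi\| .$$
The balls $B(\xi_\nu,2r)$ are disjoint, and $Nr^3=\rho^3$. From (2.4), (3.2) and the Schwarz inequality we obtain
$$\Big|\int\nabla w:\nabla\varphi+P\,\Phi(\varphi)\Big|\le(A_2\gamma|P|+C)\,\rho^{3/2}\|\nabla\varphi\|, \tag{3.3}$$
with $A_2$ numerical. By density this holds for all $\varphi\in\mathcal E_0(\Sigma)$.

**10.** *The resistance of the circuit.*

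*Lemma 4.* If $\vartheta$ is small enough in terms of $K,a,\theta$, and $n$ is large, there is a test field $\varphi$ in $\mathbb R^3\setminus\Sigma$ with
$$\Phi(\varphi)=1,\qquad\|\nabla\varphi\|\le A_3\rho^{-3/2},$$
where $A_3$ is numerical.

For each node $\nu$ we define $g_\nu$ as the difference of two smooth bumps of unit mass, both of fixed shape in the coordinates of $\nu$. The positive bump lies inside the stalk, in $B((0,0,-1),\theta/2)$. The negative bump lies outside the tree, in $B(x^*,\frac14)$. We write $g_0$ for the function belonging to the root.

*Along the branches.* Let $\mu$ be a node of generation $j\ge1$ with parent $\nu$. In the coordinates of $\nu$, apply § 2 a) twice: in $D$, and in the interior of $Q_2\cap\big(S\cup R\cup\bigcup_i(y_i+S/K)\big)$. This gives a smooth field $\psi_\mu$, supported in the cube of $\nu$ and away from $\partial T_n$, with
$$\operatorname{div}\psi_\mu=g_\mu-g_\nu,\qquad\|\nabla\psi_\mu\|^2\le CK^{3j}.$$

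*Through a hole.* Take coordinates $(x',x_3)$ centred at $\xi_\nu$, with $x_3$ along $\mathbf n$. Let $h$ be a smooth function of integral 1 with compact support in the unit disc. Put $s=\frac14(r^2+x_3^2)^{1/2}$ and
$$X=s^{-2}\,h(x'/s)\,\Big(\frac{ds}{dx_3}\,\frac{x'}s,\ 1\Big).$$
This field is divergence-free and has unit flux. It satisfies $|\nabla X|\le As^{-3}$, so $\|\nabla X\|^2\le Ar^{-3}$.

Cut $X$ off in $x_3$, between $|x_3|=d/2$ and $|x_3|=d$, where $d=aK^{-n}/4$. The resulting field meets $\partial T_n$ only in $H_\nu$. Its divergence consists of two opposite unit masses at scale $d$, one on each side of the wall.

In the coordinates of $\nu$, use § 2 a) inside $T_0$ and outside $T_0$ to carry these masses to the bumps of $g_\nu$. After a change of sign we obtain a smooth field $\omega_\nu$, supported in the cube of $\nu$ and away from $\Sigma$, with
$$\operatorname{div}\omega_\nu=-g_\nu,\qquad\|\nabla\omega_\nu\|^2\le Ar^{-3}+CK^{3n}.$$

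*Through the orifice.* We repeat this construction at $\xi$, with $\rho$ in place of $r$ and $d=\theta/4$. We use § 2 a) in the interior of $S$ and in $Q_5\setminus(\overline{Q_1}\cup S)$. This gives $\omega$ with
$$\operatorname{div}\omega=g_0,\qquad\Phi(\omega)=1,\qquad\|\nabla\omega\|^2\le A\rho^{-3}+C .$$

*Assembly.* Let $N_\mu$ be the number of tips of $\mathcal N$ which descend from $\mu$ or equal it. Put
$$\varphi=\omega+\frac1N\sum_{\nu\in\mathcal N}\omega_\nu+\sum_{\mu\ne\text{root}}\frac{N_\mu}N\,\psi_\mu .$$
The divergences cancel along each branch, and $\Phi(\varphi)=1$.

The $\omega_\nu$ have disjoint supports, so the second term has Dirichlet integral at most $(A+C\vartheta^3)\rho^{-3}$.

In generation $j$ we have $N_\mu\le b^{n-j}$ and $\sum N_\mu=N$, and at most $b$ of the supports overlap. This generation's part of the third term thus has Dirichlet integral at most $CK^{3j}b^{n-j}/N$. Since $b<K^3$, the gradient norms of these parts sum to at most
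$$C(K^{3n}/N)^{1/2}=C\vartheta^{3/2}\rho^{-3/2}.$$
Choosing $\vartheta$ small, and then $n$ large, proves the lemma.

**11.** *The speed in the orifice.*

The constants $A_2$ and $A_3$ are numerical, and we may suppose both are at least 1. We can therefore choose $\gamma=1/(4A_2A_3)$ from the outset.

Let $Y\in\mathcal E_0(\Sigma)$ represent the flux, so that $\int\nabla Y:\nabla\varphi=\Phi(\varphi)$ for all $\varphi\in\mathcal E_0(\Sigma)$. By Lemma 4, $\|\nabla Y\|\ge\rho^{3/2}/A_3$. Take $\varphi=Y$ in (3.3). Since $|P|\to\infty$, for large $n$ we find
$$|\Phi(w)|\ge\|\nabla Y\|\Big(|P|\,\|\nabla Y\|-(A_2\gamma|P|+C)\rho^{3/2}\Big)\ge\frac{|P|\rho^3}{2A_3^2}.$$

As $u$ vanishes on the tree, $\Phi(v)=\Phi(w)$. This flux crosses the lower hemisphere of centre $\xi$ and radius $t$, for almost every $t\in(\rho,2\rho)$. Hence
$$\int_{B(\xi,2\rho)}|v|\ge\rho\,|\Phi(v)|,\qquad\text{and so}\qquad\|v\|_{L^q(Q_5)}\ge c\,|P|\,\rho^{1+3/q}.$$
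For $6<q<\infty$, (3.1) and $b=K/16$ give
$$\|v\|_{L^q(Q_5)}\ge\frac cn\Big(\tfrac12K^{-3/q}b^{1/3+1/q}\Big)^n\ge\frac cn\Big(\tfrac18K^{1/3-2/q}\Big)^n, \tag{3.4}$$
with $c>0$ independent of $n$.

Choose $K$ with $K^{1/3-2/q}\ge16$. The parameters are thus fixed in the order $\gamma,\eta,K,a,\theta,\vartheta$, and the right side of (3.4) tends to infinity with $n$.

It remains to give the wall a thickness. Choose smooth compact sets $F_k\subset Q_5$ with connected complements, decreasing to $\Sigma$ and containing it in their interiors. The union of the spaces $\mathcal E(F_k)$ is dense in $\mathcal E(\Sigma)$. Therefore $u[F_k,U]\to v$ in the Dirichlet norm, and a subsequence converges almost everywhere. Fatou's lemma gives:

*Amplification theorem. For every $q>6$ and every $M$ there is a smooth compact set $F\subset Q_5$, with connected complement, such that for some unit vector $U$*
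$$\|\nabla u[F,U]\|\le1,\qquad\|u[F,U]\|_{L^q(Q_5)}\ge M .$$

The case $q=\infty$ follows from any finite one. Evaluate $u[F,U]$ at a point where it is large, and take a suitable component. This is a linear function of $U$ with large norm. After rotating $F$ we obtain:

*Corollary. For every $M$ and every unit vector $e$, there is a smooth compact set $F$, with connected complement, such that*
$$\sup\big|u[F,U]\big|\ge M\,|e\cdot U|\qquad\text{for all }U\in\mathbb R^3. \tag{3.5}$$

**12.** *Proof of the theorem on slow flows.*

Let $F$ and $u=u[F,U]$ be given by the amplification theorem, and put $\Omega=B_{20}\setminus F$. On the shell $10\le|x|\le15$, the field $u$, its suitably normalized pressure $p$, and each of their derivatives are bounded independently of $F$.

Let $\chi$ equal 1 near $\overline{B_{10}}$ and have compact support in $B_{15}$. Solve $\operatorname{div}\zeta=u\cdot\nabla\chi$ in the shell by § 2 a). Then $\chi u-\zeta$ vanishes on $\partial\Omega$ and solves the Stokes equations with the force
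$$f=-\Delta(\chi u-\zeta)+\nabla(\chi p).$$
This force is smooth, supported in the shell, and bounded by a numerical constant. The solution equals $u$ on $Q_5$, so its $L^q$ norm is at least $M$. Dividing by that constant and letting $M\to\infty$ proves the theorem.

## IV. A vessel without regular motions.

**13.** *Bounded motions.*

All open sets $G$ in this chapter lie in $B_1$. Let $\sigma=1$ for the Navier–Stokes equations and $\sigma=0$ for the Stokes equations. A *weak solution* on an interval $I$ is a field $u\in L^\infty(I;L^2)\cap L^2(I;\mathcal V(G))$ such that
$$\frac d{dt}\int u\cdot\varphi+\int\nabla u:\nabla\varphi+\sigma\int(u\cdot\nabla u)\cdot\varphi=0$$
for every test field $\varphi$ in $G$.

Let $\mathcal S_k(G)$ be the set of weak solutions on $I=(-2/k,2/k)$, for either value of $\sigma$, such that
$$|u|\le k,\qquad\|u(0)\|\ge1/k .$$
For such a solution, $u\cdot\nabla u\in L^2(I;L^2)$. The linear theory of the self-adjoint Stokes operator, which holds in every open set, shows that $u$ is continuous in $L^2$ and satisfies the energy equality. It also gives
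$$\int_I\|\nabla u\|^2dt+\sup_{I'}\|\nabla u\|^2+\int_{I'}\|\partial_tu\|^2dt\le c(k,I') \tag{4.1}$$
for every compact $I'\subset I$, with a constant independent of $G$.

For $0<h<1/k$, let $u_h$ be the mean of $u$ over $-h<t<h$. By (4.1), it solves the steady Stokes problem in $G$ with a force bounded in $L^2$ in terms of $k$ and $h$ only.

*Lemma 5.* Let $\Omega'$ be a smooth domain, and let $G_j\subset\Omega'$ be open. Suppose there is a finite subset of $\Omega'$ each of whose neighbourhoods contains $\Omega'\setminus G_j$ for large $j$. Then every sequence $u_j\in\mathcal S_k(G_j)$ has a subsequence converging in $L^2$, locally uniformly in time, to an element of $\mathcal S_k(\Omega')$.

Compactness follows from (4.1) and the theorems of Rellich and Ascoli. The conditions defining $\mathcal S_k$ pass to the limit. The limit satisfies the equation for test fields vanishing near the finite set, and these are dense in $\mathcal V(\Omega')$ by § 5.

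**14.** *Very small obstacles.*

*Lemma 6.* Let $\Omega'$ be a smooth domain and $z_1,\dots,z_l$ distinct points of it. Let $F_1,\dots,F_l$ be smooth compact sets with connected complements. Put
$$G_\varepsilon=\Omega'\setminus\bigcup_i(z_i+\varepsilon F_i).$$
Let $v_\varepsilon\in\mathcal V(G_\varepsilon)$ solve the steady Stokes problem with forces bounded in $L^2$, and suppose $v_\varepsilon\to v$ in $L^2$ as $\varepsilon\to0$. Then $v$ is continuous, and
$$v_\varepsilon(z_i+\varepsilon x)\longrightarrow u[F_i,v(z_i)](x)\quad\text{in }L^2_{\rm loc}(\mathbb R^3).$$

Let $\bar v_\varepsilon\in\mathcal V(\Omega')$ be the solution with the same force. It is bounded in $H^2$, hence in $C^{1/2}$ and in $W^{1,6}$. The field $v_\varepsilon$ is its projection on $\mathcal V(G_\varepsilon)$ for the Dirichlet norm.

Cut $\bar v_\varepsilon$ off in balls of radius comparable to $\varepsilon$ about the $z_i$, and restore the divergence by § 2 a). This gives an element of $\mathcal V(G_\varepsilon)$ at squared Dirichlet distance $O(\varepsilon)$ from $\bar v_\varepsilon$. Therefore
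$$\|\nabla(v_\varepsilon-\bar v_\varepsilon)\|^2=O(\varepsilon).$$
In particular $\bar v_\varepsilon\to v$ uniformly.

In the variable $x$, the field $(v_\varepsilon-\bar v_\varepsilon)(z_i+\varepsilon x)$ is thus bounded in $L^6(\mathbb R^3)$, with gradient bounded in $L^2(\mathbb R^3)$. The field $\bar v_\varepsilon(z_i+\varepsilon x)$ tends to the constant $v(z_i)$ in $H^1_{\rm loc}$. The rescaled force is $O(\varepsilon^{1/2})$ in $L^2$.

Every limit of $v_\varepsilon(z_i+\varepsilon x)$ is therefore a slow flow outside $F_i$ which vanishes on $F_i$, has finite Dirichlet integral, and has the value $v(z_i)$ at infinity. By § 3 it is $u[F_i,v(z_i)]$.

**15.** *Exclusion of one class of motions.*

*Lemma 7.* Let $\Omega'$ be a smooth connected domain, $B$ a ball with closure in $\Omega'$, and $k\ge1$. There is a smooth compact set $F\subset B$ such that $\Omega'\setminus F$ is connected and $\mathcal S_k(\Omega'\setminus F)$ is empty.

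Suppose the contrary. Choose distinct points $z_1,z_2,\dots$ in $B$, and attach to each a coordinate vector $e_i$. Do this so that the points carrying any one coordinate vector are dense in $B$.

Fix $l$. For $i\le l$, let $F_i$ satisfy (3.5) with $e=e_i$ and $M=l$. By our supposition, $\mathcal S_k(G_\varepsilon)$ is nonempty for all small $\varepsilon$. By Lemma 5, a sequence of its elements converges to some $u^l\in\mathcal S_k(\Omega')$.

Apply Lemma 6 to the time means of this sequence. These means are bounded by $k$, so $u[F_i,u_h^l(z_i)]$ is bounded by $k$. Then (3.5) gives
$$|e_i\cdot u_h^l(z_i)|\le k/l\qquad(i\le l,\ 0<h<1/k).$$

Now let $l\to\infty$. By Lemma 5, a subsequence of the $u^l$ converges to some $u\in\mathcal S_k(\Omega')$. For fixed $h$ the means $u_h^l$ are bounded in $H^2$, so they converge uniformly. Hence $e_i\cdot u_h(z_i)=0$ for every $i$, and $u_h=0$ in $B$.

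Letting $h\to0$ gives $u(0)=0$ in $B$. By § 2 c), $u(0)=0$ in all of $\Omega'$. This contradicts $\|u(0)\|\ge1/k$.

**16.** *Construction of the vessel.*

Start with $\Omega_0=B_1$ and $r_0=\frac12$. Suppose that a smooth connected domain $\Omega_{k-1}$ containing $\overline{B_{r_{k-1}}}$ has been chosen.

Take a ball with closure in $B_{r_{k-1}}\setminus\{0\}$. Lemma 7 gives an obstacle $F^{(k)}$ in this ball such that $\Omega_k=\Omega_{k-1}\setminus F^{(k)}$ is connected and $\mathcal S_k(\Omega_k)$ is empty.

By Lemma 5 there is $r_k<r_{k-1}/2$ such that $\mathcal S_k(G)$ is empty for every open set $G$ with
$$\Omega_k\setminus\overline{B_{r_k}}\subset G\subset\Omega_k. \tag{4.2}$$
We also take $r_k$ so small that $\overline{B_{r_k}}$ does not meet the closure of the ball just used.

Finally put
$$\Omega=B_1\setminus\Big(\{0\}\cup\bigcup_kF^{(k)}\Big).$$
This set is open and connected, and its boundary is smooth except at 0. It satisfies (4.2) for every $k$, so all the sets $\mathcal S_k(\Omega)$ are empty.

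Suppose a weak solution in $\Omega$ is bounded on an open interval of time and is nonzero at one of its instants. After a translation in time it belongs to $\mathcal S_k(\Omega)$ for large $k$, which is impossible. We have proved:

*Irregularity theorem. In $\Omega$, every weak solution of the unforced Navier–Stokes equations, or of the unforced Stokes equations, which is bounded on an interval of time vanishes on that interval.*

**17.** *Consequences.*

1) Let a turbulent solution in $\Omega$ start from a nonzero state, which may be smooth, compactly supported and as small as one wishes. By weak continuity it is nonzero on some interval $(0,t_1)$. It is then essentially unbounded on $\Omega\times I$ for every subinterval $I$ of $(0,t_1)$. Every instant of $(0,t_1)$ is thus irregular in Leray's sense, whereas in the whole space the irregular instants have measure zero.

2) Every eigenfunction $\varphi$ of the Stokes operator in $\Omega$ is unbounded, since $e^{-\lambda t}\varphi$ is a solution with $\sigma=0$. Inequality (0) therefore fails in this single domain, even with a constant allowed to depend on it.

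*N. B.* The obstacles use three dimensions in an essential way: the liquid must pass around branches which themselves carry liquid. The argument says nothing about plane motions, which Leray's expectation also covered.
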